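\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks=true,hypertexnames=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Ga}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bG}{\mathbf G}
\newcommand{\bB}{\mathbf B}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\dist}{\operatorname{dist}}

\title[Coamenable subgroups of linear groups]{Coamenable subgroups of linear groups: growth rigidity for every metric}
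\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Roblin, the critical exponent of a discrete group in negative curvature does not drop on passing to a normal subgroup with amenable quotient. We prove that for linear groups no geometry is needed. Let $\Ga$ be a finitely generated linear group, over any field, with no infinite solvable normal subgroup. Then every coamenable subgroup, normal or not, has the same critical exponent as $\Ga$ for every left-invariant metric, and this property characterizes coamenability. The equality also holds in every Zariski-dense discrete subgroup of a semisimple real algebraic group, which answers a question of Dey, Oh and Tsouvalas.

For asymmetric metrics, we show that the loss of growth in a coamenable normal subgroup comes entirely from real characters of the quotient. We also prove a cogrowth inequality for Zariski-dense normal subgroups, and for confined and invariant random subgroups. Examples show that the main theorem fails without finite generation, without linearity, or without the condition on solvable normal subgroups.
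\end{abstract}

\maketitle

\section{Introduction}
Let $\Ga$ be a non-elementary discrete group of isometries of a $\mathrm{CAT}(-1)$ space. Roblin \cite{Roblin} proved that a normal subgroup $N\lhd\Ga$ with amenable quotient has full critical exponent:
\[
 \delta_N=\delta_\Ga .
\]
Dey, Oh and Tsouvalas \cite{DOT} recently obtained this equality for Zariski-dense Borel--Anosov groups in higher rank. They showed that its directional versions, asserted in \cite{GT}, are false, and they left open whether the equality holds for all Zariski-dense discrete subgroups. We prove that it does. More generally, we show that Roblin's theorem is a property of linear groups, which depends neither on a discrete embedding nor on the choice of metric.

A \emph{length} on a group $\Ga$ is a function $\ell:\Ga\to[0,\infty)$ with $\ell(gh)\le\ell(g)+\ell(h)$. It is \emph{symmetric} if $\ell(g^{-1})=\ell(g)$. Every left-invariant metric, and every isometric action with a base point, defines a symmetric length. For a nonempty set $E\subset\Ga$ and a subgroup $H<\Ga$, put
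\begin{align*}
 \delta_E(\ell)&=\limsup_{R\to\infty}\frac1R\log\#\{g\in E:\ell(g)\le R\},\\
 \omega_{H\backslash\Ga}(\ell)&=\limsup_{R\to\infty}\frac1R\log\#\{Hg:\ell(g)\le R\}.
\end{align*}
Both take values in $[0,\infty]$. The subgroup $H$ is \emph{coamenable} if $\ell^\infty(H\backslash\Ga)$ carries a $\Ga$-invariant mean.

We call $\Ga$ \emph{admissible} if it is of one of the following two types:
\begin{itemize}
\item[(L)] a finitely generated linear group, over any field, with no infinite solvable normal subgroup;
\item[(D)] a Zariski-dense discrete subgroup of a connected semisimple real algebraic group, finitely generated or not.
\end{itemize}
Type (L) includes all finitely generated Zariski-dense subgroups of $\SL_n(\C)$, discrete or not, and their analogues in positive characteristic.

\subsection*{Rigidity for every metric}
Our main result is the following.

\begin{restatable}{theorem}{Main}\label{main}
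Let $\Ga$ be admissible and let $H<\Ga$. If $H$ is coamenable, then
\[
 \delta_H(\ell)=\delta_\Ga(\ell)\qquad\text{for every symmetric length $\ell$ on $\Ga$.}
\]
Conversely, if $\Ga$ is finitely generated and this equality holds for every word length, then $H$ is coamenable.
\end{restatable}

Taking for $\ell$ the displacement of a point in the symmetric space answers the question of \cite{DOT}, with no normality assumption.

\begin{corollary}\label{discrete}
A coamenable subgroup of a Zariski-dense discrete subgroup $\Ga$ of a connected semisimple real algebraic group has the same Riemannian critical exponent as $\Ga$.
\end{corollary}

Theorem \ref{main} applies equally to word metrics, to logarithmic heights, and to arbitrary Riemannian metrics on a closed manifold whose fundamental group is of type (L). It also has a form valid for all finitely generated linear groups. Write $\Rad\Ga$ for the largest solvable normal subgroup of $\Ga$.

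\begin{restatable}{corollary}{Radical}\label{radical}
Let $\Ga$ be any finitely generated linear group, $\ell$ a symmetric length and $H<\Ga$ coamenable. Then $\delta_H(\ell)\ge\omega_{\Rad\Ga\backslash\Ga}(\ell)$. In particular, $\delta_H(\ell)=\delta_\Ga(\ell)$ if $\delta_{\Rad\Ga}(\ell)=0$.
\end{restatable}

The relation between amenability and growth goes back to Grigorchuk \cite{Gri} and Cohen \cite{Cohen} for free groups, and to Brooks \cite{Brooks} for hyperbolic manifolds. After Roblin's work, it was established for hyperbolic groups by Coulon--Dal'Bo--Sambusetti \cite{CDS} and for strongly positively recurrent actions on hyperbolic spaces by Coulon--Dougall--Schapira--Tapie \cite{CDST}. Coulon \cite{Coulon} studied actions with a strongly contracting element. These results, like those of \cite{DOT}, rely on some negative curvature in the metric. The groups and metrics of Theorem \ref{main} need not have any.

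A group has \emph{property (FM)} if each of its actions on a set with an invariant mean has a finite orbit. This property is a consequence of Kazhdan's property (T).

\begin{restatable}{corollary}{FM}\label{fm}
An infinite finitely generated admissible group $\Ga$ has property \textup{(FM)} if and only if, for some word length $\ell$,
\[
 \sup\{\delta_H(\ell):[\Ga:H]=\infty\}<\delta_\Ga(\ell).
\]
\end{restatable}

For hyperbolic groups the link between growth gaps and (FM) appears in Skenderi--Yehuda \cite{SY}, who study how such gaps depend on the generating set.

\subsection*{Asymmetric lengths}
The counterexamples of \cite[Section 6]{DOT} show that Theorem \ref{main} fails for asymmetric lengths, already when the quotient is $\Z$. They are built from a real character. The next result says that characters are the only source of failure. Set $\bar\ell(g)=\frac12(\ell(g)+\ell(g^{-1}))$.

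\begin{restatable}{theorem}{Asym}\label{asym}
Let $\Ga$ be admissible, $\ell$ any length and $H<\Ga$ coamenable. Then
\[
 \delta_H(\ell)\ge\delta_\Ga(\bar\ell)\qquad\text{and}\qquad\delta_H(\ell)\ge\delta_{[\Ga,\Ga]}(\ell).
\]
If $H$ is also normal, then
\[
 \delta_H(\ell)=\delta_{H[\Ga,\Ga]}(\ell)=\min_{\chi\in\Hom(\Ga/H,\R)}\delta_{\{\chi\ge0\}}(\ell).
\]
\end{restatable}

In type (D) one may take $\ell=\varphi\circ\mu$, where $\mu$ is the Cartan projection and $\varphi$ is a nonnegative combination of fundamental weights. For these forms, the first inequality removes the Anosov and normality assumptions from \cite[Theorem 1.3]{DOT}. The reduction to the maximal abelian quotient was first found by Dougall and Sharp \cite{DS}, for periodic orbits of Anosov flows.

\subsection*{Subgroups that are not coamenable}
We say that $\Lambda<\Ga$ is \emph{Zariski dense} if its Zariski closure contains the identity component of the Zariski closure of $\Ga$. The space of subgroups of $\Ga$ is compact in the topology induced from $\{0,1\}^\Ga$. An \emph{invariant random subgroup} is a random subgroup whose law is invariant under conjugation.

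\begin{restatable}{theorem}{Cogrowth}\label{cogrowth}
Let $\Ga$ be admissible and let $\ell$ be a symmetric length with $\delta_\Ga(\ell)<\infty$. Then
\[
 \delta_H(\ell)+\tfrac12\,\omega_{H\backslash\Ga}(\ell)\ge\delta_\Ga(\ell),\quad\text{and hence}\quad\delta_H(\ell)\ge\tfrac12\delta_\Ga(\ell),
\]
in each of the following cases:
\begin{enumerate}
\item every limit of conjugates of $H$ is Zariski dense, for instance when $H$ is normal and Zariski dense;
\item almost surely, when $H$ is an invariant random subgroup that is almost surely Zariski dense.
\end{enumerate}
\end{restatable}

If $\Ga$ is Zariski dense in a simple adjoint group, this covers all confined subgroups and all nontrivial invariant random subgroups (Lemma \ref{density}). In negative curvature, inequalities of this kind are due to Jaerisch--Matsuzaki \cite{JM}, Coulon \cite{Coulon}, Choi--Gekhtman--Yang--Zheng \cite{CGYZ} and Gekhtman--Levit \cite{GL}. For normal subgroups of Borel--Anosov groups, the bound $\frac12\delta_\Ga$ is proved in the appendix to \cite{DOT}.

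\subsection*{The role of the hypotheses}
None of the three conditions in (L) can be removed; see Section \ref{s:sharp}. Finite generation is perhaps the least expected: $\operatorname{PSL}_2(\Q)$ is coamenable in $\PGL_2(\Q)$, yet it has smaller growth with respect to the height.

The converse in Theorem \ref{main} uses all word metrics, whereas a single one suffices for hyperbolic groups \cite{CDS}. One metric is not enough for $F_2\times F_2$. We do not decide whether it is enough when the Zariski closure of $\Ga$ is simple.

\subsection*{Ideas of the proofs}
Everything rests on a statement that mentions no metric. It says that multiplication by an arbitrary finite set becomes almost injective once a random connecting element is inserted.

\begin{restatable}{theorem}{Factor}\label{factor}
Let $\Ga$ be admissible, $\Lambda<\Ga$ Zariski dense and $0<\e<1$. There exist $c_1,\dots,c_m\in\Lambda$ and $C\ge1$ with the following property. For every nonempty finite set $A\subset\Ga$, one can declare certain triples $(a,i,g)\in A\times\{1,\dots,m\}\times\Ga$ to be \emph{good} so that:
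\begin{enumerate}
\item for every $a\in A$ and $g\in\Ga$, at least $(1-\e)m$ indices $i$ give a good triple;
\item every $z\in\Ga$ equals $ac_ig$ for at most $M(A):=C(1+\log|A|)^C$ good triples.
\end{enumerate}
\end{restatable}

We call $(c_1,\dots,c_m)$ a tuple of \emph{$\e$-connectors}. Theorem \ref{factor} is related to the product theorems for free and hyperbolic groups \cite{Raz,DSt}. Connecting elements in general position are a device of Abels--Margulis--Soifer \cite{AMS}, and Quint \cite{Quint} used them to count in higher rank.

The usual way to control the overlap of shadows is to sort the elements of $A$ by their Cartan projections. This is too expensive here, since for a general length there may be as many Cartan projections as elements. Instead we count the attracting points of $A$ in balls around a given flag. For most connectors, this count doubles at the scale of each shadow containing the flag, and it can double only $\log_2|A|$ times. To replace discreteness, we run this argument at two successive finite sets of absolute values, chosen as in Guentner--Higson--Weinberger \cite{GHW}.

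To deduce Theorem \ref{main}, we average the logarithmic derivative of a Poincar\'e series against the invariant mean. This idea is Roblin's, and we follow the form it takes in \cite[Section 4]{DOT}. The shadow lemma used there needs both hyperbolicity and normality, and Theorem \ref{factor} takes its place.

\subsection*{Organization}
Section \ref{s:shadow} bounds the overlap of shadows, and Section \ref{s:factor} deduces Theorem \ref{factor}. Section \ref{s:mean} contains the amenable averaging, and Section \ref{s:word} the converse. Theorem \ref{cogrowth} is proved in Section \ref{s:cogrowth}. The examples are in Section \ref{s:sharp}.

\section{Overlap of shadows at finitely many places}\label{s:shadow}
In this section $K$ is a field and $\bG$ is a split, simply connected semisimple $K$-group. Fix a split maximal torus $\bT$ and a Borel subgroup $\bB=\bT\bU$, with set of simple roots $\Delta$. For $\alpha\in\Delta$, let $V_\alpha$ be the irreducible representation whose highest weight is the fundamental weight $\omega_\alpha$, and let $d_\alpha=\dim V_\alpha$. Put $\cF=\bG(K)/\bB(K)$. A flag $\xi=g\bB\in\cF$ determines a line $\xi_\alpha\subset V_\alpha$, the image under $g$ of the highest weight line.

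\subsection*{Places and norms}
By a \emph{place} $w$ of $K$ we mean an absolute value that comes either from a discrete valuation or from an embedding $K\to\C$. In the first case $K_w$ is the completion, and in the second $K_w=\C$. A subset of $\bG(K_w)$ is \emph{bounded} if every regular function is bounded on it.

We use the following standard facts; see \cite[\S4.4]{BT} and \cite[I.10.4, II.2]{Jantzen} for the non-archimedean case. There is a bounded subgroup $\cK<\bG(K_w)$ such that
\[
 \bG(K_w)=\cK T^+\cK=\cK\,\bB(K_w)=\bB(K_w)\,\cK,
\]
where $T^+=\{t\in\bT(K_w):|\alpha(t)|\ge1\text{ for all }\alpha\in\Delta\}$. Each $V_\alpha\otimes K_w$ has a basis $e_1,e_2,\dots$ of weight vectors whose associated norm is $\cK$-invariant. Here the norm is the Hermitian norm over $\C$, and the supremum norm otherwise. We may take $e_1$ of weight $\omega_\alpha$ and $e_2$ of weight $\omega_\alpha-\alpha$. The weight of every later $e_j$ is obtained from that of $e_2$ by subtracting simple roots. On $\mathbb P(V_\alpha\otimes K_w)$ we use the $\cK$-invariant metric
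\[
 \dist([x],[y])=\frac{\|x\wedge y\|}{\|x\|\,\|y\|}.
\]

For each $a\in\bG(K)$ and each $w$, fix a decomposition $a=ktl$ with $k,l\in\cK$ and $t\in T^+$. Set
\[
 \tau_{\alpha,w}(a)=|\alpha(t)|,\qquad p_{\alpha,w}(a)=[ke_1].
\]
If $te_j=t_je_j$ in $V_\alpha$, then the operator norm of $a$ is $\|a\|_\alpha=|t_1|$, and
\begin{equation}\label{gap}
 |t_j|\le|t_2|=|t_1|/\tau_{\alpha,w}(a)\qquad(j\ge2).
\end{equation}

\begin{lemma}[General position]\label{gp}
Let $\Lambda<\bG(K)$ be Zariski dense, let $W$ be a finite set of places, and let $n\ge1$. There exist $F\subset\Lambda$ with $|F|=n$ and $0<\kappa<1$ such that, for all $w\in W$ and $\alpha\in\Delta$:
\begin{enumerate}
\item $\|f\|_\alpha\le\kappa^{-1}$ for all $f\in F$;
\item for every vector $x$ and every linear form $\phi$ on $V_\alpha\otimes K_w$, fewer than $d_\alpha^2$ elements $f\in F$ satisfy $|\phi(fx)|<\kappa\|\phi\|\|x\|$.
\end{enumerate}
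\end{lemma}

\begin{proof}
By Burnside's theorem, $\bG$ spans $\operatorname{End}V_\alpha$. So the elements of $\bG$ lying in a given proper subspace of $\operatorname{End}V_\alpha$ form a proper closed subset. Since $\bG$ is irreducible and $\Lambda$ is dense, we can choose the elements of $F$ one at a time so that, for each $\alpha$, any $d_\alpha^2$ or fewer of them are linearly independent in $\operatorname{End}V_\alpha$.

Given $\phi$ and $x$, there is a rank one operator $E$ of norm $1$ with $|\phi(Ex)|=\|\phi\|\|x\|$. Any $d_\alpha^2$ elements of $F$ form a basis of $\operatorname{End}V_\alpha$, and the coordinates of $E$ in this basis are bounded in terms of $F$ and $w$. This gives (2) for small $\kappa$, and (1) is clear.
\end{proof}

\subsection*{Elements facing a common flag}
We say that $a$ \emph{$\kappa$-faces} $\zeta\in\cF$ at $w$ if
\[
 \|ay\|\ge\kappa\|a\|_\alpha\|y\|\qquad\text{for all }\alpha\in\Delta\text{ and }y\in(a^{-1}\zeta)_\alpha .
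\]
The flags that $a$ faces form its shadow. The next lemma is a version of the familiar fact that a point of a Weyl cone is determined by its Cartan projection.

\begin{lemma}\label{position}
For every place $w$ and all $\kappa>0$, $Q\ge1$, there is a bounded set $\Omega\subset\bG(K_w)$ with the following property. If $a,a'$ both $\kappa$-face a flag $\zeta$ at $w$, and
\[
 Q^{-1}\le\tau_{\alpha,w}(a)/\tau_{\alpha,w}(a')\le Q\qquad(\alpha\in\Delta),
\]
then $a^{-1}a'\in\Omega$.
\end{lemma}

\begin{proof}
Write $\zeta=k\bB$ with $k\in\cK$, and $a=k\,tu\,l$ with $t\in\bT(K_w)$, $u\in\bU(K_w)$ and $l\in\cK$. The line $(a^{-1}\zeta)_\alpha$ is spanned by the unit vector $l^{-1}e_1$, whose image under $a$ has norm $|\omega_\alpha(t)|$. Therefore
\begin{equation}\label{iwa}
 \kappa\|a\|_\alpha\le|\omega_\alpha(t)|\le\|a\|_\alpha .
\end{equation}
Let $e_1^*$ be the first coordinate form on $V_\alpha$. The form $e_1^*\circ(tu)=\omega_\alpha(t)\,e_1^*\circ u$ has norm at most $\|a\|_\alpha$. Hence $\|e_1^*\circ u\|\le\kappa^{-1}$ for every $\alpha$.

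The morphism $\bU\to\bigoplus_\alpha V_\alpha^*$, $u\mapsto(e_1^*\circ u)_\alpha$, is an orbit map. It is injective, because the stabilizers of the lines spanned by the forms $e_1^*$ intersect in the opposite Borel subgroup. Its image is closed, because $\bU$ is unipotent \cite[Proposition 4.10]{Borel}. It is thus a finite morphism. So every regular function on $\bU$ satisfies a monic equation whose coefficients are polynomials in the coordinates of the forms $e_1^*\circ u$. It follows that $u$ is bounded in terms of $\kappa$.

In the same way $a'=k\,t'u'l'$, with the same $k$ and with $u'$ bounded. Each $\omega_\alpha$ is a rational combination of simple roots, so $\|a\|_\alpha/\|a'\|_\alpha$ is bounded above and below in terms of $Q$. By \eqref{iwa}, $t^{-1}t'$ is bounded. Hence so is $a^{-1}a'=l^{-1}u^{-1}(t^{-1}t')u'l'$.
\end{proof}

\subsection*{Counting the scales}
The essential point in the following proposition is that the bound depends only on the cardinality of $A$, and not on the size of its elements.

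\begin{proposition}\label{overlap}
Let $\Lambda<\bG(K)$ be Zariski dense, let $W$ be a finite set of places, and let $\e>0$. There exist a nonempty finite set $F\subset\Lambda$ and bounded sets $\Omega_w\subset\bG(K_w)$, $w\in W$, with the following property. For every nonempty finite $A\subset\bG(K)$, one can declare certain triples $(a,f,\xi)\in A\times F\times\cF$ to be good so that:
\begin{enumerate}
\item for all $a$ and $\xi$, at least $(1-\e)|F|$ elements $f$ give a good triple;
\item for every $\zeta\in\cF$, the set
\[
 A(\zeta)=\{a\in A: af\xi=\zeta\text{ for some good }(a,f,\xi)\}
\]
splits into at most $(1+\log_2|A|)^{|W||\Delta|}$ classes, and $a^{-1}a'\in\Omega_w$ for all $w\in W$ whenever $a,a'$ lie in the same class.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $n\ge1$ with $3|W|\sum_\alpha d_\alpha^2\le\e n$, and take $F$ and $\kappa$ from Lemma \ref{gp}. Fix $A$. We first work with one pair $(w,\alpha)$, which we omit from the notation. For $q\in\mathbb P(V\otimes K_w)$ and $r>0$, put
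\[
 N(q,r)=\#\{b\in A:\dist(p(b),q)\le r\}.
\]
For $\tau\ge1$, put
\[
 r_-(\tau)=\frac{\kappa^4}{3\tau},\qquad r_+(\tau)=\frac{3}{\kappa^2\tau}.
\]

Fix $a=ktl\in A$ and $\xi\in\cF$. Let $\tau=\tau(a)$, and let $x$ be a unit vector in the line $\xi_\alpha$. For $f\in F$, set
\[
 y^f=lfx,\qquad q_f=[afx],
\]
so that $\|y^f\|\le\kappa^{-1}$. Call $f$ \emph{transverse} if the first coordinate of $y^f$ satisfies $|y^f_1|\ge\kappa$. By Lemma \ref{gp}, fewer than $d^2$ elements are not transverse. If $f$ is transverse, then \eqref{gap} gives
\begin{equation}\label{face}
 \|afx\|\ge\kappa^2\|a\|\,\|fx\|\qquad\text{and}\qquad\dist(q_f,p(a))\le\frac1{\kappa^2\tau}.
\end{equation}
Moreover, the linear form $v\mapsto y_1^f(lv)_2-y_2^f(lv)_1$ has norm at least $\kappa$. Applying Lemma \ref{gp} to it, we find that for all $f'\in F$, with fewer than $d^2$ exceptions,
\begin{equation}\label{spread}
 \dist(q_f,q_{f'})\ge\frac{|t_1t_2|\,|y_1^fy_2^{f'}-y_2^fy_1^{f'}|}{|t_1|^2\,\|y^f\|\,\|y^{f'}\|}\ge\frac{\kappa^4}{\tau}.
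\end{equation}

Consider the closed balls of radius $r_-(\tau)$ about the points $q_f$, with $f$ transverse. By \eqref{spread}, each point lies in fewer than $d^2$ of them. By \eqref{face}, they are all contained in the ball of radius $2/(\kappa^2\tau)$ about $p(a)$. Let $n_0=N(p(a),2/(\kappa^2\tau))$; note that $n_0\ge1$, since $a\in A$. Then
\[
 \sum_{f\text{ transverse}}N(q_f,r_-(\tau))\le d^2n_0 .
\]
So at most $2d^2$ transverse elements have $N(q_f,r_-(\tau))>n_0/2$. On the other hand, \eqref{face} gives $N(q_f,r_+(\tau))\ge n_0$ for every transverse $f$. We conclude that all but at most $3d^2$ elements $f\in F$ are transverse and satisfy
\begin{equation}\label{double}
 N(q_f,r_+(\tau))\ge\max\{1,\,2N(q_f,r_-(\tau))\}.
\end{equation}
Declare $(a,f,\xi)$ good if $f$ has these two properties for every pair $(w,\alpha)$. The choice of $n$ gives (1).

To prove (2), fix $\zeta$ and a pair $(w,\alpha)$, and set $Q=9\kappa^{-6}$. For a good triple with $af\xi=\zeta$, the point $q_f$ is $\zeta_\alpha$, which does not depend on the triple. Suppose that $\tau_1<\dots<\tau_J$ are values of $\tau$ on $A(\zeta)$ with $\tau_{j+1}\ge Q\tau_j$. Then $r_+(\tau_{j+1})\le r_-(\tau_j)$, so \eqref{double} yields
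\[
 |A|\ge N(\zeta_\alpha,r_+(\tau_1))\ge2N(\zeta_\alpha,r_+(\tau_2))\ge\dots\ge2^{J-1}.
\]
Hence the values of $\tau_{\alpha,w}$ on $A(\zeta)$ are covered by at most $1+\log_2|A|$ intervals of the form $[\tau,Q\tau)$. Sort the elements of $A(\zeta)$ according to these intervals, for all pairs $(w,\alpha)$ at once. By \eqref{face}, every element of $A(\zeta)$ $\kappa^2$-faces $\zeta$ at every $w\in W$. Lemma \ref{position} now provides the sets $\Omega_w$.
\end{proof}

\section{Almost unique factorization}\label{s:factor}
For a discrete group, Proposition \ref{overlap} at a single place already bounds the size of each class. For a general linear group, there may be no finite set of places at which the group is discrete. We get around this by choosing the places in two stages, the second depending on the bound obtained in the first.

\subsection*{Two sets of places}
The following is a variant of the discrete embeddability of finitely generated fields \cite{GHW}.

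\begin{lemma}\label{places}
Let $K$ be a finitely generated field and $\mathcal R\subset K$ a finitely generated subring. There is a finite set of places $W_1$ such that, for every $C_1$, there is a finite set of places $W_2$ for which
\[
 \{x\in\mathcal R:|x|_w\le C_1\text{ for }w\in W_1,\ |x|_w\le C_2\text{ for }w\in W_2\}
\]
is finite for every $C_2$.
\end{lemma}

\begin{proof}
Prime fields are perfect. So $K$ is a finite separable extension of the fraction field $K_0$ of $\mathcal R_0$, where $\mathcal R_0$ is $\Z[t_1,\dots,t_n]$ or $\mathbb F_p[t_1,\dots,t_n]$. Fix a basis $(b_j)$ of $K$ over $K_0$, and a nonzero $q\in\mathcal R_0$ such that $\mathcal R\subset\bigoplus_j\mathcal R_0[1/q]\,b_j$. The coordinates of $x\in K$ are $x_j=\operatorname{Tr}(xb_j^*)$, where $(b_j^*)$ is the dual basis. Hence a bound for $x$ at the finitely many places above a place $w_0$ of $K_0$ gives a bound for every $x_j$ at $w_0$.

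Let $W_1$ consist of the places above the valuations attached to the irreducible factors of $q$ and, if $n\ge1$, to the total degree. Suppose that $x\in\mathcal R$ is bounded by $C_1$ on $W_1$. Then each $q^Nx_j$ is a polynomial in $\mathcal R_0$ of degree at most $D$, where $N$ and $D$ depend only on $C_1$. In characteristic $p$ there are finitely many such polynomials, and we take $W_2=\emptyset$.

In characteristic zero, the points of $\C^n$ with algebraically independent coordinates are Zariski dense. Choose finitely many of them such that a complex polynomial of degree at most $D$ is determined by its values there. They define embeddings $K_0\to\C$, and we let $W_2$ be the set of places above these. A bound on $W_2$ then bounds the integer coefficients of the polynomials $q^Nx_j$.
\end{proof}

\Factor*

\begin{proof}
We may assume that $\Ga$ is infinite.

\smallskip\noindent\emph{Step 1: reduction to a split group.}
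Let $\mathbf L$ be the Zariski closure of $\Ga$ over an algebraically closed field, which we take to be $\C$ in type (D). Put $\Ga_0=\Ga\cap\mathbf L^\circ$. Let $\bG_{\rm ad}$ be the adjoint group of the quotient of $\mathbf L^\circ$ by its radical, and let $\theta:\Ga_0\to\bG_{\rm ad}$ be the natural map. Its kernel is finite: in type (L) it is a solvable normal subgroup of $\Ga$, and in type (D) it lies in the finite center of $\mathbf L$.

Let $\bG$ be the simply connected cover of $\bG_{\rm ad}$. Let $\tilde\Ga$ and $\tilde\Lambda$ be the preimages in $\bG$ of $\theta(\Ga_0)$ and $\theta(\Lambda\cap\Ga_0)$. Both are Zariski dense. In type (D), $\tilde\Ga$ is discrete in $\bG(K)$, with $K=\C$. In type (L), $\tilde\Ga$ is finitely generated. Its matrix entries, in a fixed closed embedding of the split group $\bG$ into some $\SL_N$, then lie in a finitely generated subring $\mathcal R$ of a finitely generated field $K$.

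\smallskip\noindent\emph{Step 2: the theorem for $\tilde\Ga$.}
In type (L), take $W_1$ from Lemma \ref{places}. Apply Proposition \ref{overlap} to $\tilde\Lambda$, $W_1$ and $\e/2$, obtaining $F_1$ and bounded sets $\Omega_w$ for $w\in W_1$. Let $C_1$ bound the matrix entries on these sets, and take the corresponding $W_2$ from Lemma \ref{places}. In type (D), let $W_1=\emptyset$ and $F_1=\{e\}$, and let $W_2$ consist of the usual absolute value of $\C$.

In both cases, apply Proposition \ref{overlap} to $\tilde\Lambda$, $W_2$ and $\e/2$, obtaining $F_2$ and bounded sets $\Omega'_w$ for $w\in W_2$. By Lemma \ref{places} or by discreteness, the set
\[
 E=\{h\in\tilde\Ga:h\in\Omega_w\text{ for }w\in W_1,\ \ h\in F_1\Omega'_wF_1^{-1}\text{ for }w\in W_2\}
\]
is finite.

The connectors are the products $f_1f_2$, indexed by $F_1\times F_2$. Let $A\subset\tilde\Ga$ be finite and nonempty. Declare $(a,(f_1,f_2),g)$ good if both of the following hold:
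\begin{itemize}
\item $(a,f_1,f_2g\bB)$ is good for the set $A$ in the first application;
\item $(af_1,f_2,g\bB)$ is good for the set $AF_1$ in the second.
\end{itemize}
Fix $a$ and $g$. For each $f_2$, the first condition fails for a proportion at most $\e/2$ of the elements $f_1$. For each $f_1$, the second fails for a proportion at most $\e/2$ of the elements $f_2$. This proves (1).

For (2), fix $z$ and $(f_1,f_2)$, and put $\zeta=z\bB$. A good triple with product $z$ is then determined by $a$, and it satisfies $a\in A(\zeta)$ and $af_1\in(AF_1)(\zeta)$. Sort these elements $a$ by the class of $a$ and the class of $af_1$. This produces at most
\[
 (1+\log_2|A|)^{|W_1||\Delta|}\,(1+\log_2|AF_1|)^{|W_2||\Delta|}
\]
classes. If $a,a'$ lie in the same one, then $a^{-1}a'\in E$. So each class has at most $|E|$ elements, and (2) follows.

\smallskip\noindent\emph{Step 3: descent to $\Ga$.}
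Let $\tilde c_i$ be the connectors of Step 2. Choose $c_i\in\Lambda\cap\Ga_0$ such that $\tilde c_i$ lifts $\theta(c_i)$. For each $\gamma\in\Ga_0$, fix a lift $\tilde\gamma\in\tilde\Ga$ of $\theta(\gamma)$. Using fixed finite sets of coset representatives, write $a=ra_0$ and $g=g_0r'$ with $a_0,g_0\in\Ga_0$. Declare $(a,i,g)$ good if $(\tilde a_0,i,\tilde g_0)$ is good for the set $\{\tilde a_0:a\in A\}$.

Property (1) is inherited. If $ac_ig=z$, then $\tilde a_0\tilde c_i\tilde g_0$ is a lift of $\theta(r^{-1}zr'^{-1})$, so it takes boundedly many values. The map $a\mapsto\tilde a_0$ has fibers of bounded size, and $(a,i)$ determines $g$. Hence (2) is inherited too, with a larger constant.
\end{proof}

Taking $\e=\frac12$ and counting the good triples with $g\in B$ gives a product theorem.

\begin{corollary}\label{product}
An admissible group $\Ga$ contains a finite set $F$ such that, for some $C\ge1$ and all nonempty finite $A,B\subset\Ga$,
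\[
 |AFB|\ge\frac{|A|\,|B|}{C(1+\log|A|)^C}.
\]
\end{corollary}

\section{Coamenability and critical exponents}\label{s:mean}
We now combine Theorem \ref{factor} with an invariant mean. For later use we allow actions that are not transitive. The stabilizer of $x$ is denoted by $\Ga_x$.

\begin{proposition}\label{avg}
Let $\Ga$ be admissible and let $\ell$ be a length. Let $X$ be a right $\Ga$-set with an invariant mean $\mathfrak m$, and suppose that $\delta:=\sup_{x\in X}\delta_{\Ga_x}(\ell)$ is finite. Then there is a character $\chi:\Ga\to\R$, which vanishes on the kernel of the action and satisfies $\chi\le\delta\ell$, with the following property. For every $\e>0$ there is $C$ such that
\begin{equation}\label{key}
 \#\{g\in\Ga:\ell(g)\le R,\ \chi(g)\ge k\}\le Ce^{(1+\e)(\delta R-k)}
\end{equation}
for all $R\ge0$ and $k\in\R$.
\end{proposition}

\begin{proof}
Fix $s\in(\delta,\delta+1]$. Choose a base point in each orbit, and let $o(x)$ be the base point of the orbit of $x$. Define
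\[
 U(x)=\sum_{g:\,xg=o(x)}e^{-s\ell(g)}.
\]
The sum runs over a coset of $\Ga_{o(x)}$, so $0<U(x)<\infty$. Subadditivity gives $U(x)\ge e^{-s\ell(a)}U(xa)$. Therefore the function $b_a(x)=\log U(xa)-\log U(x)$ satisfies
\begin{equation}\label{lip}
 -s\ell(a^{-1})\le b_a\le s\ell(a).
\end{equation}
Since $b_{aa'}(x)=b_a(x)+b_{a'}(xa)$, the formula $\chi_s(a)=\mathfrak m(b_a)$ defines a character. It vanishes on the kernel of the action, and $\chi_s\le s\ell$.

Let $0<\e<1$, and take $\e$-connectors $c_1,\dots,c_m$. Choose $L$ with $\ell(c_i^{\pm1})\le L$ for all $i$. Let $A$ be any nonempty finite set on which $\ell\le R$ and $\chi_s\ge k$. For $a\in A$, $1\le i\le m$ and $y\in X$, put
\[
 P_{a,i}(y)=\frac1{U(y)}\sum_{\substack{g:\,yg=o(y)\\(a,i,g)\text{ good}}}e^{-s\ell(g)}\in[0,1].
\]
By Theorem \ref{factor}(1),
\begin{equation}\label{most}
 \frac1m\sum_{i=1}^mP_{a,i}(y)\ge1-\e\qquad(a\in A,\ y\in X).
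\end{equation}
Next we use $\ell(ac_ig)\le R+L+\ell(g)$ and Theorem \ref{factor}(2). For every $x\in X$, they give
\begin{equation}\label{conv}
 e^{-s(R+L)}\sum_{a,i}P_{a,i}(xac_i)\,U(xac_i)\le M(A)\,U(x).
\end{equation}

Define two bounded functions on $A\times\{1,\dots,m\}\times X$ by
\[
 P=P_{a,i}(xac_i),\qquad\beta=s(R+L)-b_{ac_i}(x).
\]
By \eqref{lip}, $\beta\ge0$. Let $\mathbb E$ denote the uniform average in $(a,i)$ combined with the mean $\mathfrak m$ in $x$. The invariance of $\mathfrak m$ and \eqref{most} give $\mathbb E(P)\ge1-\e$. Dividing \eqref{conv} by $U(x)$ gives
\[
 \mathbb E(Pe^{-\beta})\le\frac{M(A)}{m|A|}.
\]
Finally, since $\chi_s(ac_i)\ge k-sL$, we have $\mathbb E(\beta)\le sR-k+2sL$.

Set $T=\mathbb E(\beta)/(1-\e)\ge0$. By convexity, $e^{-\beta}\ge e^{-T}(1+T-\beta)$. Since $P\beta\le\beta$, it follows that
\[
 \mathbb E(Pe^{-\beta})\ge e^{-T}\bigl((1+T)(1-\e)-\mathbb E(\beta)\bigr)=(1-\e)e^{-T}.
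\]
Comparing the two bounds for $\mathbb E(Pe^{-\beta})$, and using $M(A)=O(|A|^\e)$, we obtain
\begin{equation}\label{sbound}
 |A|\le C\exp\Bigl(\frac{sR-k}{(1-\e)^2}\Bigr),
\end{equation}
where $C$ does not depend on $A$, $R$, $k$ or $s$.

The group $\Ga$ is countable, and the characters $\chi_s$ are pointwise bounded by \eqref{lip}. So they converge pointwise to a character $\chi$ along some sequence $s\downarrow\delta$. Clearly $\chi\le\delta\ell$, and $\chi$ vanishes on the kernel of the action. If $A$ is a finite set on which $\ell\le R$ and $\chi\ge k$, then $\chi_s\ge k-1$ on $A$ far enough along the sequence. Thus \eqref{sbound} holds with $\delta R-k+1$ in place of $sR-k$. As $\e$ is arbitrary, and the set in \eqref{key} is empty when $\delta R<k$, this proves \eqref{key}.
\end{proof}

\Asym*

\begin{proof}
We may assume that $\delta=\delta_H(\ell)$ is finite, since otherwise all the claims are immediate. Conjugation by a fixed element changes $\ell$ by a bounded amount, so conjugate subgroups have equal exponents. Apply Proposition \ref{avg} to $X=H\backslash\Ga$. Taking $k=0$ in \eqref{key} gives
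\[
 \delta_{[\Ga,\Ga]}(\ell)\le\delta_{\{\chi\ge0\}}(\ell)\le\delta.
\]
If $H$ is normal, then $\chi$ vanishes on $H$. Every character $\chi'$ of $\Ga/H$ satisfies $H\subset H[\Ga,\Ga]\subset\{\chi'\ge0\}$, and the formula for $\delta_H(\ell)$ follows.

It remains to bound $\delta_\Ga(\bar\ell)$. If $\bar\ell(g)\le R$, then $|\chi(g)|\le2\delta R$. Divide these elements into $O(R^3)$ classes according to the integers
\[
 R_1=\lceil\ell(g)\rceil,\qquad R_2=\lceil\ell(g^{-1})\rceil,\qquad k=\lfloor\chi(g)\rfloor.
\]
Applying \eqref{key} to a class and to its inverse bounds its size by both
\[
 Ce^{(1+\e)(\delta R_1-k)}\qquad\text{and}\qquad Ce^{(1+\e)(\delta R_2+k+1)}.
\]
Since $R_1+R_2\le2R+2$, the geometric mean of these bounds is $O(e^{(1+\e)\delta R})$. Hence $\delta_\Ga(\bar\ell)\le\delta$.
\end{proof}

For symmetric $\ell$ we have $\bar\ell=\ell$. This proves the first assertion of Theorem \ref{main}, and with it Corollary \ref{discrete}.

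\Radical*

\begin{proof}
The subgroup $\Rad\Ga$ is Zariski closed in $\Ga$, so $\bar\Ga=\Ga/\Rad\Ga$ is linear \cite[Theorem 6.4]{Weh}. Hence $\bar\Ga$ is of type (L). Lift its connectors to $\Ga$. If a finite set $A\subset\Ga$ injects into $\bar\Ga$, call $(a,i,g)$ good when its image is good for the image of $A$. Both conclusions of Theorem \ref{factor} then hold for $A$.

The proof of Proposition \ref{avg} therefore bounds the size of every such $A$. If $\delta=\delta_H(\ell)$ is finite, it follows that $O(e^{(1+\e)\delta R})$ cosets of $\Rad\Ga$ meet $\{\ell\le R,\ \chi\ge0\}$. If a coset meets $\{\ell\le R\}$, then it or its inverse is among these. This proves the inequality. For the last assertion, note that a coset contains at most $\#\{h\in\Rad\Ga:\ell(h)\le2R\}$ elements of length at most $R$.
\end{proof}

\section{Word metrics detect coamenability}\label{s:word}
In this section $\Ga$ is finitely generated and admissible. Fix a finite symmetric generating set $S_0$ containing $e$, and let $\nu$ be the uniform probability measure on $S_0$. Let $\pi_H$ be the quasi-regular representation on $\ell^2(H\backslash\Ga)$. By the Kesten--Eymard criterion \cite{Eymard}, $H$ is coamenable if and only if $\|\pi_H(\nu)\|=1$. We turn a spectral gap into a growth gap by choosing generators on which a large power of $\nu$ is nearly constant.

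\begin{proposition}\label{gapprop}
For every $0<\rho<1$, there exist a word length $\ell$ and $\eta>0$ such that $\delta_H(\ell)\le\delta_\Ga(\ell)-\eta$ for all $H<\Ga$ with $\|\pi_H(\nu)\|\le\rho$.
\end{proposition}

\begin{proof}
The constants $C_j$ below depend neither on $n$ nor on $H$. The nonzero values of $\nu^{*n}$ lie in $[|S_0|^{-n},1]$. So some level set
\[
 A=\{g:2^{-j-1}<\nu^{*n}(g)\le2^{-j}\}
\]
has $\nu^{*n}$-measure at least $1/(C_1n)$. In particular $2^j\le C_1n|A|$. Let $H$ be as in the statement. Since $1_A\le2^{j+1}\nu^{*n}$, and $\pi_H$ preserves positivity,
\[
 1\le\|\pi_H(1_A)\|\le2^{j+1}\rho^n\le2C_1n\rho^n|A|.
\]

Take $F$ from Corollary \ref{product}, and let $\ell$ be the word length of
\[
 S=S_0\cup AF\cup(AF)^{-1}.
\]
Then $\|\pi_H(1_S)\|\le|S_0|+2|F|\,\|\pi_H(1_A)\|\le C_2n\rho^n|A|$. The ball of radius $k$ is $S^k$. The number of words of length $k$ in $S$ that represent an element of $H$ is a diagonal matrix entry of $\pi_H(1_S)^k$. Hence
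\[
 e^{\delta_H(\ell)}\le C_2n\rho^n|A|.
\]
On the other hand, $\log|A|\le n\log|S_0|$, so Corollary \ref{product} gives
\[
 |S^{k+1}|\ge|AFS^k|\ge\frac{|A|\,|S^k|}{C_3n^{C_3}}.
\]
Thus $e^{\delta_\Ga(\ell)}\ge|A|/(C_3n^{C_3})$. It suffices to choose $n$ with $C_2C_3n^{C_3+1}\rho^n<1$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\FM*

\begin{proof}
Suppose that $\Ga$ has (FM). Then $\|\pi_H(\nu)\|$ is bounded away from $1$ over all $H$ of infinite index. Otherwise, a disjoint union of infinite coset spaces would have almost invariant vectors, and hence an invariant mean. Proposition \ref{gapprop} gives the gap.

Conversely, let $X$ be a $\Ga$-set with an invariant mean and no finite orbit, and let $\ell$ be a word length. For any character $\chi$, at least half of each ball lies in $\{\chi\ge0\}$. So Proposition \ref{avg} gives $\delta_\Ga(\ell)\le\sup_x\delta_{\Ga_x}(\ell)$, and there is no gap.
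\end{proof}

\section{Normal, confined and invariant random subgroups}\label{s:cogrowth}
Here we use the freedom in Theorem \ref{factor} to choose the connectors inside a given Zariski-dense subgroup. Counting conjugates of fixed elements is a standard way to obtain the factor $\frac12$; see, for example, the appendix to \cite{DOT}.

\Cogrowth*

\begin{proof}
We omit $\ell$ from the notation. Write $B_R=\{\ell\le R\}$, and fix $R_j\to\infty$ with $R_j^{-1}\log|B_{R_j}|\to\delta_\Ga$. For a tuple $c=(c_1,\dots,c_m)$ of $\frac12$-connectors, put
\[
 A_R(H,c)=\{a\in B_R:c_1,\dots,c_m\in a^{-1}Ha\}.
\]
We claim that the first inequality holds for $H$ as soon as, for some $c$ and some $\vartheta>0$,
\begin{equation}\label{many}
 |A_{R_j}(H,c)|\ge\vartheta|B_{R_j}|\quad\text{for infinitely many }j.
\end{equation}

Let $A=A_R(H,c)$ be nonempty, and let $n_R$ be the number of cosets $Hg$ that meet $B_R$. By the Cauchy--Schwarz inequality, at least $|A|^2/n_R$ pairs $(a,a')\in A^2$ satisfy $Ha=Ha'$. For each such pair, some triple $(a,i,a'^{-1})$ is good, and
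\[
 ac_ia'^{-1}=(ac_ia^{-1})(aa'^{-1})\in H.
\]
With $L=\max_i\ell(c_i)$, Theorem \ref{factor}(2) gives
\[
 |H\cap B_{2R+L}|\ge\frac{|A|^2}{n_RM(A)}.
\]
Since $\delta_\Ga<\infty$, the factor $M(A)$ is at most polynomial in $R$. Under \eqref{many} we get $2\delta_H\ge2\delta_\Ga-\omega_{H\backslash\Ga}$, which proves the claim. The second inequality follows from $\omega_{H\backslash\Ga}\le\delta_\Ga$.

In case (1), each subgroup in the closure of the conjugacy class of $H$ contains a tuple of $\frac12$-connectors. Containing a given tuple is an open condition, so by compactness finitely many tuples suffice for all conjugates. One of them satisfies \eqref{many}.

In case (2), suppose that the first inequality fails with positive probability. This event is invariant under conjugation, so after conditioning we may assume that it fails almost surely. There are only countably many tuples. Hence some tuple $c$ of $\frac12$-connectors lies in $H$ with probability $2\vartheta>0$. By invariance, $|A_R(H,c)|$ has expectation $2\vartheta|B_R|$. It is therefore at least $\vartheta|B_R|$ with probability at least $\vartheta$. So \eqref{many} holds with probability at least $\vartheta$, a contradiction.
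\end{proof}

A subgroup is \emph{confined} if some finite set $P\subset\Ga-\{e\}$ meets all of its conjugates. Limits of conjugates of a confined subgroup are again confined. The following form of the Borel density theorem shows that the hypotheses of Theorem \ref{cogrowth} are automatic in the simple case.

\begin{lemma}\label{density}
Let $\Ga$ be a countable Zariski-dense subgroup of a connected simple adjoint group $\mathbf L$ over an algebraically closed field. Then every confined subgroup of $\Ga$ is Zariski dense, and an invariant random subgroup is almost surely trivial or Zariski dense.
\end{lemma}

\begin{proof}
Exhaust the regular functions on $\mathbf L$ by finite-dimensional subspaces $\mathcal P_1\subset\mathcal P_2\subset\cdots$. As in Lemma \ref{gp}, choose $\gamma_1,\gamma_2,\ldots\in\Ga$ so that, for each $D$, any $\dim\mathcal P_D$ of the points $\gamma_D,\gamma_{D+1},\dots$ define independent linear forms on $\mathcal P_D$. Then every infinite subsequence is Zariski dense. Suppose that $u\ne e$ and that $\gamma_nu\gamma_n^{-1}\in H$ for infinitely many $n$. The Zariski closure of $H$ then contains the conjugacy class of $u$, and so it equals $\mathbf L$.

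If $H$ is confined, some $u\in P$ has this property. If an invariant random subgroup is neither trivial nor Zariski dense with positive probability, condition on that event. Choose $u\ne e$ that lies in $H$ with positive probability. The events $\{\gamma_nu\gamma_n^{-1}\in H\}$ all have this same probability, so with positive probability infinitely many of them occur. This is a contradiction.
\end{proof}

\section{Sharpness: the hypotheses cannot be removed}\label{s:sharp}
Each of the first three examples satisfies two of the conditions in (L) and violates the conclusion of Theorem \ref{main}. The fourth concerns the converse.

\subsection*{Solvable normal subgroups}
The group $\Z[1/2]\rtimes\Z$ is finitely generated, linear and amenable, and it has exponential growth. Its trivial subgroup is coamenable and has exponent zero.

\subsection*{Finite generation}
The group $\Ga=\PGL_2(\Q)$ has no nontrivial solvable normal subgroup. The subgroup $H=\operatorname{PSL}_2(\Q)$ is normal with abelian quotient. Represent $g\in\Ga$ by a primitive integer matrix, unique up to sign, and let $\ell(g)$ be the logarithm of its Euclidean operator norm. A $2\times2$ matrix has the same norm as its adjugate, so $\ell$ is a symmetric length. The number of elements of norm at most $N$ is comparable to $N^4$. Thus $\delta_\Ga(\ell)=4$.

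An element of $H$ of norm at most $N$ gives an integer solution of $ad-bc=m^2$ with all variables bounded by $N$. If $bc\ne0$, then by the divisor bound each of the $O(N^3)$ choices of $(a,d,m)$ leaves $N^{o(1)}$ choices of $(b,c)$. If $bc=0$, there are $O(N^3)$ solutions. Hence
\[
 \delta_H(\ell)\le3<4=\delta_\Ga(\ell).
\]

\subsection*{Linearity}
Let $\Ga=F_2\wr\Z$, with the word length of the standard generators, and let $H=\bigoplus_\Z F_2$. A nontrivial normal subgroup of $\Ga$ meets $H$ nontrivially. Taking commutators, it then contains a nontrivial normal subgroup of a copy of $F_2$, so it is not amenable.

The growth series of $F_2$ is $f(x)=(1+x)/(1-3x)$, and $f(1/4)=5$. Let $(g_j)\in H$, and let $[-p,q]$ be the smallest interval containing $0$ and its support. Its length is $2(p+q)+\sum_j|g_j|$. So the growth series of $H$ converges whenever $0<x<1/3$ and $x^2f(x)<1$, in particular for some $x>1/4$.

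Now let $t$ be the generator of $\Z$. The elements $g_0tg_1t\cdots g_{n-1}t$, with $g_j\in F_2$, are distinct and have length at most $n+\sum_j|g_j|$. So the growth series of $\Ga$ is at least $\sum_n(xf(x))^n$, which diverges at $x=1/4$. Therefore $\delta_H<\log4\le\delta_\Ga$, although $\Ga/H\simeq\Z$.

\subsection*{A single word metric}
The group $F_2\times F_2$ is of type (L). For its standard generators, both the whole group and the factor $F_2\times\{e\}$ have exponent $\log3$, but this factor is not coamenable. So the converse in Theorem \ref{main} cannot be stated for one arbitrary word metric.

\end{document}
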